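\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\enuma}[1]{\begin{enumerate}[\textup{(}a\textup{)}] {#1} \end{enumerate}}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\mr}{\mathrm}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\wn}{\mathrm{wn}}

\begin{document}

\title[Traces and the Baum--Connes conjecture for $PGL_3$]{Traces and the Baum--Connes conjecture with coefficients for $p$-adic $PGL_3$}
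\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $F$ be a non-archimedean local field. The Baum--Connes conjecture with coefficients is open for $PGL_3(F)$, where Lafforgue's strong property (T) obstructs the known methods. We prove the part of that conjecture which is detected by traces. For every unital coefficient algebra, each class in $K_0$ of the reduced crossed product has the same traces as a class in the image of the assembly map.

It follows that the trace conjecture holds for all subgroups of $GL_3$ over a global function field and of unitary groups in three variables over CM fields. The torsion-free ones satisfy the Kadison--Kaplansky conjecture. These groups include non-uniform lattices of higher rank, which do not have the property of rapid decay.

The proof moves a K-theory class to the walls of the building by means of a perturbation determinant, and evaluates it there with a regularized trace.
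\end{abstract}

\tableofcontents

\section*{Introduction}

For a reductive group $G$ over a non-archimedean local field $F$, the K-theory of $C_r^*(G)$ is now understood from two sides. On the geometric side, Lafforgue \cite{Laf1} proved the Baum--Connes conjecture \cite{BCH} for $G$. On the spectral side, Solleveld \cite{Sol1} determined the K-theory of affine Hecke algebras, and by now $K_*(C_r^*(G))$ itself has been described in terms of equivariant K-theory \cite{Sol3,ClCr}. One motive given in \cite{Sol1} is to establish the Baum--Connes conjecture for further groups, built from reductive ones.

The natural tool for that is the conjecture with coefficients. It says that the assembly map
\[
\mu_A : K_*^{\mr{top}}(G;A) \to K_*(A \rtimes_r G)
\]
is bijective for every separable $G$-$C^*$-algebra $A$. In this form it passes to closed subgroups and to many extensions \cite{ChEc}. Kasparov and Skandalis \cite{KaSk} showed that $\mu_A$ is injective, and that its image is the range of an idempotent $\gamma$. If all simple factors of $G$ have rank at most one, then $\gamma = 1$.

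In higher rank surjectivity is a well-known open problem, already for $PGL_3(F)$. The spectral approach is not available, since $A \rtimes_r G$ need not be of type I. Lafforgue proved that $SL_3(F)$ has a strong form of property (T), and explained why this blocks the geometric approach \cite{Laf2,Laf3}. (A proof of the conjecture with coefficients for these groups was announced in \cite{Sol2}. To our knowledge that preprint has been withdrawn, and we do not use it.)

The most tangible consequences of surjectivity concern traces. Suppose that $G$ is unimodular and totally disconnected, and that $A$ is unital. Then every $G$-invariant tracial state $\tau$ of $A$ has a dual trace $\hat\tau (f) = \tau (f(1))$, which defines a homomorphism
\[
\hat\tau : K_0 (A \rtimes_r G) \to \R .
\]
On the image of $\mu_A$, the values of $\hat\tau$ are governed by index theory. This is how the Baum--Connes conjecture implies gap labelling theorems, the trace conjecture and the Kadison--Kaplansky conjecture. These implications are a serious test: the recent preprint \cite{OAI} disproves the Baum--Connes conjecture for a certain discrete group by exhibiting a projection of irrational trace. We show that nothing like that can happen for $PGL_3(F)$, whatever the coefficients.

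\begin{thmintro}\label{thm:A} \textup{[see Theorem \ref{thm:3.3}]} \\
Let $G$ be a closed unimodular subgroup of $GL_3(F)$ or of $PGL_3(F)$, and let $A$ be a separable unital $G$-$C^*$-algebra. For every $x \in K_0 (A \rtimes_r G)$ there is an $x'$ in the image of $\mu_A$ such that
\[
\hat\tau (x) = \hat\tau (x') \quad \text{for all $G$-invariant tracial states $\tau$ of $A$.}
\]
\end{thmintro}

In fact $x' = \gamma x$. Since there is no restriction on $A$, the argument can be applied to several local fields one after the other, and that gives access to arithmetic groups. For a discrete group $\Gamma$, let $\Lambda^\Gamma \subset \Q$ be the ring generated by the inverses of the orders of the finite subgroups. The trace conjecture, in the form due to L\"uck \cite{Luc}, asserts that $\hat\tau (K_0 (C_r^*(\Gamma))) \subset \Lambda^\Gamma$.

\begin{thmintro}\label{thm:B} \textup{[see Theorem \ref{thm:4.1}]} \\
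Let $\Gamma$ be a subgroup of $GL_3(k)$ for a global function field $k$, or of the unitary group of a three-dimensional Hermitian space over a CM field. Then $\Gamma$ satisfies the trace conjecture, and so does every extension of $\Gamma$ by a countable amenable normal subgroup. If such a group is torsion-free, then its reduced $C^*$-algebra has no idempotents besides $0$ and $1$.
\end{thmintro}

For $A = \C$ and a cocompact lattice $G$, Theorem \ref{thm:A} follows from \cite{Laf1} and the property of rapid decay, proven by Ramagge, Robertson and Steger \cite{RRS} (see \cite{BoNg} for a recent approach). Certain coefficient algebras of algebraic origin can be treated with the orbit method \cite{CEN,ELN}. Neither technique reaches groups like $SL_3(\F_q[t])$ or $SU(2,1)(\Z[i,1/5])$, which are covered by Theorem \ref{thm:B}. They contain amenable subgroups of exponential growth, so they do not have rapid decay. As far as we know, Theorem \ref{thm:A} is the first result towards surjectivity with arbitrary unital coefficients for a simple algebraic group of higher rank.

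We derive it from a statement about a compactification $\overline\Sigma$ of the set of simplices of the building, a variant of Werner's compactification by lattices of smaller rank \cite{Wer}.

\begin{thmintro}\label{thm:C} \textup{[see Theorem \ref{thm:2.6}]} \\
In the setting of Theorem \ref{thm:A}, $\hat\tau$ vanishes on the kernel of
\[
K_0 (A \rtimes_r G) \to K_0 \big( (C(\overline\Sigma) \otimes A) \rtimes_r G \big) .
\]
\end{thmintro}

The stabilizers of points of $\overline\Sigma$ are compact or lie in proper parabolic subgroups, so on the right hand side the conjecture is known.

Our model for Theorem \ref{thm:C} is Connes' proof \cite{Con} of the Kadison--Kaplansky conjecture for free groups. It uses the Fredholm module of Julg and Valette \cite{JuVa}, whose commutators have finite rank. In higher rank one cannot proceed like that, because Puschnigg \cite{Pus} has shown that there are no interesting finitely summable Fredholm modules. Instead we use a pair of homomorphisms, in the sense of Cuntz \cite{Cun}, whose difference is not compact but is supported near the walls of one type. (Ideals attached to the individual walls also occur in Yuncken's work \cite{Yun} on $SL_3(\C)$.) These walls are trees, and two of them have at most one point where they meet from different directions. This leads to a Hilbert--Schmidt estimate which holds for all elements of the crossed product, and which takes the place of rapid decay. With it we construct a regularized trace on a spectrally invariant algebra of operators along the walls.\\

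We fall short of the conjecture with coefficients itself: we do not exclude classes outside the image of $\mu_A$ on which all traces vanish. The geometric input is special to buildings of type $\tilde A_2$. We prove nothing about other simple groups of higher rank or about $SL_3(\R)$, and in particular nothing about $SL_3(\Z)$.

\section{The building}

\subsection{Relative position of lattices} \

In this paragraph we attach to every vertex $m$ of the building a pairing of all the simplices other than $\{m\}$.

Let $\mf o$ be the ring of integers of $F$, let $\varpi$ be a uniformizer and put $q = |\mf o / \varpi \mf o|$. The vertices of the building of $PGL_3(F)$ are the homothety classes $[L]$ of $\mf o$-lattices in $F^3$. The neighbours of $[L]$ are the $[N]$ with $L \subsetneq N \subsetneq \varpi^{-1} L$. A simplex is a nonempty set of mutual neighbours. We denote the set of simplices by $\Sigma$ and the graph distance by $d$.

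For lattices $L$ and $M$ there is a basis of $F^3$ such that
\begin{equation}\label{eq:1.1}
M = \bigoplus\nolimits_i \mf o f_i , \qquad L = \bigoplus\nolimits_i \varpi^{n_i} \mf o f_i , \qquad n_1 \leq n_2 \leq n_3 .
\end{equation}
Here $n_1$ is maximal with $L \subset \varpi^{n_1} M$, and $n_3$ is minimal with $\varpi^{n_3} M \subset L$. We write $n_i (L)$ when $M$ is understood. For $v = [L]$ and $m = [M]$ we put
\[
a_m (v) = n_3 - n_2 , \qquad b_m (v) = n_2 - n_1 .
\]
Then $d(v,m) = a_m (v) + b_m (v)$. The $n_i$ are monotone in $L$ and in $M$, so $a_m (v)$ and $b_m (v)$ change by at most 1 when $v$ or $m$ moves along an edge. We call $\{ v : b_m (v) = 0\}$ the \emph{wall} of $m$.

We will use two height functions and two flows towards $m$:
\begin{align*}
& D_m = a_m + 2 b_m , && \rho_m [L] = [L \cap \varpi^{n_1 + 1} M] , \\
& D_m^* = 2 a_m + b_m , && \theta_m [L] = [L + \varpi^{n_3 - 1} M] .
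\end{align*}
Passing to dual lattices exchanges $a$ with $b$, $D$ with $D^*$ and $\rho$ with $\theta$. The following is immediate from \eqref{eq:1.1}.
\begin{itemize}
\item Where $b_m \geq 1$, $\rho_m$ lowers $b_m$ by 1 and preserves $a_m$. Where $b_m = 0 < a_m$, it lowers $a_m$ by 1 and preserves $b_m$.
\item Where $a_m \geq 1$, $\theta_m$ lowers $a_m$ by 1 and preserves $b_m$.
\item Where $a_m \geq 2$, we have $\rho_m \theta_m = \theta_m \rho_m$.
\end{itemize}

\begin{lem}\label{lem:1.1}
Neighbours have different values of $D_m$, and of $D_m^*$. Let $v = [L] \neq m$.
\enuma{
\item Scale $L$ so that $n_1 = 0$. The neighbours of $v$ where $D_m$ is smaller are the $[N]$ with $L \subsetneq N \subset M \cap \varpi^{-1} L$. Among them, $D_m$ is minimal only at $\rho_m (v)$.
\item Put $L^+ = L + \varpi^{n_3 - 1} M$. The neighbours of $v$ where $D_m^*$ is smaller are the $[N]$ with $\varpi L^+ \subset N \subsetneq L$. Among them, $D_m^*$ is minimal only at $\theta_m (v)$.
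}
\end{lem}
\begin{proof}
When $n_1 = 0$, $D_m [L]$ is the length of $M/L$. Let $L \subsetneq N \subsetneq \varpi^{-1} L$. If $N \subset M$, then $n_1 (N) = 0$ and $D_m [N] < D_m [L]$. Otherwise $n_1 (\varpi N) = 0$ and $\varpi N \subsetneq L$, so $D_m [N] > D_m [L]$. As $n_1 = 0$ and $L \neq M$, the lattice $M \cap \varpi^{-1} L$ lies strictly between $L$ and $\varpi^{-1} L$, and its class is $\rho_m (v)$. This proves the claims about $D_m$. The others follow by duality.
\end{proof}

For $\sigma \in \Sigma$, let $t_m (\sigma)$ be the vertex of $\sigma$ where $D_m$ is maximal, and let $t_m^* (\sigma)$ be the vertex where $D_m^*$ is maximal. For $\sigma \neq \{m\}$ we define $\Phi_m (\sigma)$ by adding the vertex $\rho_m (t_m (\sigma))$ to $\sigma$ if it is absent, and removing it if it is present. By Lemma \ref{lem:1.1}.a, $\Phi_m (\sigma)$ is a simplex with the same $t_m$. Thus $\Phi_m$ is an involution of $\Sigma \setminus \{\{m\}\}$, which changes the parity of the dimension. Since $\rho_m$ lowers $D_m^*$, we also have
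\begin{equation}\label{eq:1.2}
t_m^* (\Phi_m (\sigma)) = t_m^* (\sigma) .
\end{equation}

\subsection{A compactification} \

We check that away from the wall of $m$ the involution $\Phi_m$ does not change when $m$ moves a little, and we construct $\overline\Sigma$.

For $R \geq 1$ we define the reduction of a vertex as
\[
\red_{m,R} [L] = (\varpi^{-n_1} L + \varpi^R M) / \varpi^R M .
\]
A function on $\Sigma$ is called \emph{$(m,R)$-local} if its value at $\sigma$ depends only on the set $\{ \red_{m,R}(v) : v \in \sigma \}$.

\begin{lem}\label{lem:1.2}
\enuma{
\item Let $d(m,m') \leq r$. Then $\red_{m',R}(v)$ and $D_{m'}(v) - D_m (v)$ are determined by $\red_{m,R+r}(v)$.
\item Neighbours at which $b_m \geq R$ have the same image under $\red_{m,R}$.
\item If $a_m (v) > R$, then $\red_{m,R}(\theta_m v) = \red_{m,R}(v)$.
}
\end{lem}
\begin{proof}
(a) Choose representatives with $\varpi^r M \subset M' \subset M$ and $n_1 (L) = 0$. Let $k$ be maximal with $L \subset \varpi^k M'$, so $k \leq 0$. Then $\varpi^{R+r} M \subset \varpi^{k+R} M'$. Hence $k$ and $L + \varpi^{k+R} M'$ depend only on $L + \varpi^{R+r} M$. Further $D_{m'}(v) - D_m (v) = -3k - \mr{length}(M/M')$.\\
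(b) Represent both vertices by lattices with $n_1 = 0$. By the proof of Lemma \ref{lem:1.1}, one contains the other. Both reductions are free of rank one over $\mf o / \varpi^R \mf o$, so they are equal.\\
(c) When $n_1 = 0$, we have $n_3 - 1 \geq R$.
\end{proof}

\begin{cor}\label{cor:1.3}
For every $r \geq 1$ there is a $C$ such that the following holds whenever $d(m,m') \leq r$.
\enuma{
\item If $b_m \geq C$ at a vertex of $\sigma$, then $\Phi_m (\sigma) = \Phi_{m'}(\sigma)$, and every $(m,r)$-local function has the same value at $\sigma$ and at $\Phi_m (\sigma)$.
\item If $a_m \geq C$ at a vertex of $\sigma$, then $t_m^* (\sigma) = t_{m'}^* (\sigma)$, and $\theta_m = \theta_{m'}$ at all vertices within distance 1 of $\sigma$.
}
\end{cor}
\begin{proof}
(a) For large $C$, Lemma \ref{lem:1.2} shows that $\red_{m,r}$ and $D_{m'} - D_m$ are constant on the vertices within distance 2 of $\sigma$. By Lemma \ref{lem:1.1}, $t_m$ and $\rho_m$ depend only on the differences of $D_m$ along edges. Part (b) is dual.
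\end{proof}

By Lemma \ref{lem:1.2}.a, the algebra $\mc C_0$ of all functions on $\Sigma$ that are $(m,R)$-local for some $R$ does not depend on $m$. Its closure in $\ell^\infty (\Sigma)$ is a separable unital $C^*$-algebra $C(\overline\Sigma)$, with a continuous action of $PGL_3(F)$.

\begin{lem}\label{lem:1.4}
There are invariant open subsets $\Sigma \subset \Sigma' \subset \overline\Sigma$, with $\Sigma$ discrete, such that $\Sigma' \setminus \Sigma$ and $\overline\Sigma \setminus \Sigma'$ admit continuous equivariant maps to the Grassmannians of planes and of lines in $F^3$.
\end{lem}
\begin{proof}
Letting $R \to \infty$, a point of $\overline\Sigma$ is a set of at most three $\mf o$-submodules of $M$, none contained in $\varpi M$. Any two of them satisfy $\varpi L \subset L'$, because that holds on $\Sigma$. So they all span the same subspace of $F^3$. Its dimension is lower semicontinuous, and where the dimension is constant the subspace varies continuously. By Nakayama's lemma, the points where the dimension is 3 are isolated, so they form $\Sigma$. Let $\Sigma'$ be the set where the dimension is at least 2.
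\end{proof}

\subsection{Translation along walls} \

Next we describe the self-similarity of a neighbourhood of a wall, and the way in which two walls meet.

A directed edge is a pair $e = (L,L^+)$, up to homothety, where $L \subset L^+$ and $L^+ / L$ has length one. We associate to it:
\begin{itemize}
\item the set $\St (e)$ of simplices which contain $[L]$ and have all their vertices of the form $[N]$ with $\varpi L^+ \subset N \subset L$;
\item the set $\Sh (e)$ of vertices $m$ with $a_m [L] \geq 1$ and $\theta_m [L] = [L^+]$.
\end{itemize}
For $m \in \Sh (e)$, Lemma \ref{lem:1.1}.b says that $\St (e) = \{ \sigma : t_m^* (\sigma) = [L] \}$. Hence the sets $\St (e) \times \Sh (e)$ partition $\{ (\sigma,m) : a_m (t_m^* \sigma) \geq 1 \}$.

We call a pair of edges $e' = (L^-,L)$, $e = (L,L^+)$ \emph{straight} if $\varpi L^+ \not\subset L^-$. For a given $e$ there are $q^2$ such $e'$, one for each plane in $L / \varpi L$ that does not contain the line $\varpi L^+ / \varpi L$. For a straight pair, the inclusion $L^- \to L$ induces an isomorphism $L^- / \varpi L \to L / \varpi L^+$. Thus $N \mapsto N + \varpi L^+$ gives a dimension-preserving bijection
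\begin{equation}\label{eq:1.3}
\St (e') \to \St (e) .
\end{equation}

\begin{lem}\label{lem:1.5}
\enuma{
\item The set $\{ m \in \Sh (e') : a_m [L^-] \geq 2 \}$ is the disjoint union of the $\Sh (e)$, over all $e$ such that $(e',e)$ is straight.
\item Let $(e',e)$ be straight and $m \in \Sh (e)$. Then \eqref{eq:1.3} is induced by $\theta_m$, and on all vertices involved it lowers $a_m$ by 1 and preserves $b_m$.
\item If moreover $a_m [L^-] \geq 3$, then \eqref{eq:1.3} commutes with $\Phi_m$.
}
\end{lem}
\begin{proof}
(a) If $m \in \Sh (e')$ and $a_m [L^-] \geq 2$, then \eqref{eq:1.1} shows that applying $\theta_m$ twice to $[L^-]$ yields a straight pair. Conversely, let $(e',e)$ be straight and $m \in \Sh (e)$. Put $n = n_3 (L)$, so that $\varpi L^+ = \varpi L + \varpi^n M$. By straightness $\varpi^n M \not\subset L^-$. Hence $n_3 (L^-) = n+1$, while $n_1$ and $n_2$ are the same for $L^-$ as for $L$. Thus $a_m [L^-] \geq 2$ and $L^- + \varpi^n M = L$.\\
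(b) Let $\varpi L \subset N \subset L^-$. Then $n_3 (N) = n+1$ and $n_2 (N) \leq n_2 (L) + 1 \leq n$. So $a_m [N] \geq 1$ and $\theta_m [N] = [N + \varpi^n M] = [N + \varpi L^+]$.\\
(c) By \eqref{eq:1.2}, $\Phi_m$ preserves $\St (e')$ and $\St (e)$. On the vertices of $\St (e')$ we have $a_m \geq 2$. There $\theta_m$ is injective, commutes with $\rho_m$ and lowers $D_m$ by 1, so it also commutes with $t_m$.
\end{proof}

We say that $m$ and $m'$ \emph{agree at} $v$ if $a_m (v) \geq 1$, $a_{m'}(v) \geq 1$ and $\theta_m (v) = \theta_{m'}(v)$. The next lemma is where the type $\tilde A_2$ matters most. The point is that the bound does not depend on $d(m,m')$.

\begin{lem}\label{lem:1.6}
For every $R$ there is a $C_R$ with the following property. For any $m$ and $m'$, there are at most $C_R$ vertices $v$ with $b_m (v) \leq R$ and $b_{m'}(v) \leq R$ at which $m$ and $m'$ do not agree.
\end{lem}
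\begin{proof}
The $v$ with $a_m (v) = 0$ or $a_{m'}(v) = 0$ lie in two balls of radius $R$, so we disregard them.

First let $R = 0$. Fix $M$, and scale $L$ and $M'$ so that $L \subset M$ and $L \subset M'$, both with nonzero cyclic quotient. The unique simple submodules of $M/L$ and $M'/L$ correspond to $\theta_m (v)$ and $\theta_{m'}(v)$. If these differ, then $M \cap M' = L$. In particular $M / (M \cap M')$ and $M' / (M \cap M')$ are cyclic, which forces $n_2 (M') = 0$. This determines $M'$ within its homothety class. So there is at most one such $v = [M \cap M']$.

In general, given $v$, replace $f_1$ by $\varpi^{-b_m (v)} f_1$ in the description \eqref{eq:1.1} of $M$. That yields a vertex $\tilde m$ with
\[
d(m,\tilde m) \leq R, \qquad b_{\tilde m}(v) = 0, \qquad a_{\tilde m}(v) = a_m (v), \qquad \theta_{\tilde m}(v) = \theta_m (v) .
\]
Define $\tilde m'$ similarly. By the case $R = 0$, $v$ is determined by $(\tilde m, \tilde m')$, and the number of such pairs is bounded in terms of $R$ and $q$.
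\end{proof}

\section{Traces}

Throughout this section $G$ is a second countable, unimodular, totally disconnected, locally compact group, with a continuous homomorphism $G \to PGL_3(F)$. In particular $G$ may be any countable discrete group, and the homomorphism need not be proper. We let $A$ be a separable unital $G$-$C^*$-algebra with a $G$-invariant tracial state $\tau$.

\subsection{Equivariant kernels} \

We realize the crossed products in a semifinite von Neumann algebra, and transfer the geometry of the previous section to it.

Let $K \subset G$ be a compact open subgroup that fixes a vertex $m_0$. We normalize the Haar measure by $\mr{vol}(K) = 1$ and denote the projection associated to $K$ by $\langle K \rangle$. Put
\[
\mc B = \langle K \rangle (A \rtimes_r G) \langle K \rangle \; \subset \;
\mc T = \langle K \rangle \big( (C(\overline\Sigma) \otimes A) \rtimes_r G \big) \langle K \rangle .
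\]
As $K$ shrinks, the $\langle K \rangle$ form an approximate unit. So the K-theory of both crossed products is the direct limit of that of these corners.

Write $Y = G/K$, $y_0 = K$ and $m(gK) = g m_0$. An element $f$ of $\mc T$ with compact support in $G$ corresponds to the $G$-equivariant kernel $k(gK,g'K) = g \cdot f(g^{-1} g')$ on $Y \times Y$. Let $\mc T_0$ consist of the equivariant kernels which are supported on finitely many $G$-orbits and take values in the algebraic tensor product $\mc C_0 \otimes A$. It is a dense $*$-subalgebra of $\mc T$. The kernels with values in $A$ form a dense $*$-subalgebra $\mc B_0$ of $\mc B$. For each $k \in \mc T_0$ there is an $r$ such that
\begin{equation}\label{eq:2.1}
k(y,y') \text{ is $(m(y),r)$-local, and vanishes if } d(m(y),m(y')) > r .
\end{equation}
On $\mc B$ we have $\hat\tau (k) = \tau (k(y_0,y_0))$, which is a tracial state.

Put $\Omega = \Sigma \times Y$ and let $A''$ be the closure of $A$ in the GNS representation of $\tau$. Let $\mc N$ be the von Neumann algebra of $G$-invariant elements of $B(\ell^2 \Omega) \bar\otimes A''$. We regard these as matrices $T(\omega,\omega')$ with entries in $A''$, and define
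\[
\Tr (T) = \sum\nolimits_{\sigma \in \Sigma} \tau \big( T((\sigma,y_0),(\sigma,y_0)) \big) .
\]
As $G$ is unimodular, $\sum_y \beta (y_0,y) = \sum_y \beta (y,y_0)$ for every invariant function $\beta : Y \times Y \to [0,\infty]$. Therefore $\Tr (T T^*) = \Tr (T^* T)$, and $\Tr$ is a faithful normal trace. It is semifinite because the building is locally finite. We denote the associated trace norm and Hilbert--Schmidt norm by $\| \cdot \|_1$ and $\| \cdot \|_2$. The formula
\[
\lambda (k) ((\sigma,y),(\sigma',y')) = \delta_{\sigma,\sigma'} \, k(y,y')(\sigma)
\]
is a direct sum of corners of regular representations, so it defines a unital $*$-homomorphism $\lambda : \mc T \to \mc N$.

For $\omega = (\sigma,y) \in \Omega$ and $m = m(y)$ we put $a(\omega) = a_m (t_m^* \sigma)$ and $b(\omega) = b_m (t_m^* \sigma)$. Consider the following projections in $\mc N$:
\[
w_R \text{ onto } \{ b \leq R \}, \qquad c_j \text{ onto } \{ a \leq j \} .
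\]
Notice that $\Tr (w_R c_j) < \infty$. We need two $G$-invariant partitions of $\Omega$.
\begin{itemize}
\item The \emph{coarse blocks} are the sets $\Omega_e = \St (e) \times \{ y : m(y) \in \Sh (e) \}$ and the singletons $\{\omega\}$ with $a(\omega) = 0$.
\item The \emph{fine blocks} are the sets $\Omega_{e',e} = \St (e') \times \{ y : m(y) \in \Sh (e) \}$ with $(e',e)$ straight, and the singletons $\{\omega\}$ with $a(\omega) \leq 1$.
\end{itemize}
By Lemma \ref{lem:1.5} the fine blocks refine the coarse blocks, and the maps \eqref{eq:1.3} give bijections $\Omega_{e',e} \to \Omega_e$. Together these form an equivariant $q^2$-to-one map
\[
\theta : \{ a \geq 2 \} \to \{ a \geq 1 \} ,
\]
which preserves $y$ and $b$.

Let $\E$ and $\E'$ be the compressions of $\mc N$ to the fine blocks and to the coarse blocks, respectively. They are trace-preserving conditional expectations. For $T \in \mc N$ we define $\Theta (T) \in \mc N$ by
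\[
\Theta (T) (\omega,\omega') = \left\{ \begin{array}{ll}
T(\theta \omega, \theta \omega') & \text{if } \omega, \omega' \text{ lie in one } \Omega_{e',e} , \\
0 & \text{otherwise.}
\end{array} \right.
\]
Then $\Theta = \Theta \circ \E'$, and $\Theta$ is a $*$-homomorphism on the range of $\E'$. For $T$ of trace class
\begin{equation}\label{eq:2.2}
\Tr (\Theta T) = q^2 \, \Tr ((1 - c_0) T) \qquad \text{and} \qquad \| \Theta T \|_1 \leq q^2 \| T \|_1 .
\end{equation}

\subsection{A regularized trace} \

Operators along the walls are usually not of trace class, since the walls grow like $q^{2a}$. If they are almost invariant under $\theta$, then one can nevertheless sum this geometric series.

For $T \in \mc N$ we write
\[
\partial T = T - \E T , \qquad \partial' T = T - \E' T , \qquad \Delta T = \E T - \Theta T .
\]
Notice that $\| \partial' T \|_2 \leq \| \partial T \|_2$. We endow
\[
\mc S_R = \{ T \in w_R \mc N w_R : \| \partial T \|_2 < \infty ,\ \| \Delta T \|_1 < \infty \}
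\]
with the complete norm $\| T \| + \| \partial T \|_2 + \| \Delta T \|_1$. It contains $w_R$ and all trace class elements of $w_R \mc N w_R$, and $\mc S_R \subset \mc S_{R+1}$. On $\bigcup_R \mc S_R$ we define
\[
\varphi (T) = \Tr (\Delta T) - q^2 \, \Tr (c_0 T) .
\]
This is continuous on each $\mc S_R$, and it depends only on the diagonal entries $T(\omega,\omega)$. By \eqref{eq:2.2}
\begin{equation}\label{eq:2.3}
\varphi (T) = (1 - q^2) \Tr (T) \qquad \text{if $T$ is of trace class.}
\end{equation}

\begin{prop}\label{prop:2.1}
\enuma{
\item $\mc S_R$ is a Banach $*$-algebra with unit $w_R$ (for an equivalent norm).
\item An element of $\mc S_R$ which is invertible in $w_R \mc N w_R$ is invertible in $\mc S_R$.
\item $\varphi$ is a trace on $\mc S_R$.
}
\end{prop}
\begin{proof}
(a) We have $\E (ST) = \E S \, \E T + \E (\partial S \, \partial T)$, and similarly for $\E'$. It follows that
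\begin{align}
\partial (ST) & = \partial \big( \partial S \cdot T + \E S \cdot \partial T \big) , \nonumber \\
\Delta (ST) & = \Delta S \cdot \E T + \Theta S \cdot \Delta T + \E (\partial S \, \partial T) - \Theta (\partial' S \, \partial' T) . \label{eq:2.4}
\end{align}
With \eqref{eq:2.2} this gives
\begin{align*}
\| \partial (ST) \|_2 & \leq \| \partial S \|_2 \| T \| + \| S \| \, \| \partial T \|_2 , \\
\| \Delta (ST) \|_1 & \leq \| \Delta S \|_1 \| T \| + \| S \| \, \| \Delta T \|_1 + (1 + q^2) \| \partial S \|_2 \| \partial T \|_2 .
\end{align*}
(b) We argue as for the differential norms of \cite{BlCu}. By the above estimates, the norm of $T^n$ in $\mc S_R$ is $O(n^2 \| T \|^{n})$. Hence $w_R - T$ is invertible in $\mc S_R$ whenever $\| T \| < 1$. Now let $S \in \mc S_R$ be invertible in $w_R \mc N w_R$. Its inverse lies in the $C^*$-algebra $\overline{\mc S_R}$, so we can approximate it by $S' \in \mc S_R$. Then $S S'$ and $S' S$ are invertible in $\mc S_R$, and so is $S$.\\
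(c) The projection $c_0$ is central in the range of $\E'$. Thus
\[
\Tr (c_0 S T) = \Tr (c_0 \, \E' S \, \E' T) + \Tr (c_0 \, \partial' S \, \partial' T) .
\]
Combining this with \eqref{eq:2.4} and \eqref{eq:2.2}, we find
\begin{align*}
\varphi (ST) = \; & \Tr (\Delta S \, \Delta T) + \Tr (\Delta S \, \Theta T + \Theta S \, \Delta T) + \Tr (\partial S \, \partial T) \\
& - q^2 \, \Tr (\partial' S \, \partial' T) - q^2 \, \Tr (c_0 \, \E' S \, \E' T) .
\end{align*}
Each of the five terms is symmetric in $S$ and $T$.
\end{proof}

For a piecewise smooth loop $V$ in $\mc S_R^\times$ we define the winding number
\[
\wn (V) = \frac{1}{2 \pi i} \oint \varphi (V^{-1} \mr{d} V) .
\]
As $\varphi$ is a continuous trace, the 1-form $\varphi (V^{-1} \mr{d} V)$ on $\mc S_R^\times$ is closed \cite{HaSk}. By Proposition \ref{prop:2.1}.b, two such loops that are uniformly close in the operator norm are linearly homotopic in $\mc S_R^\times$. Consequently $\wn$ extends to a homotopy invariant of continuous loops in $\overline{\mc S_R}^{\,\times}$, where only the operator norm is involved.

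Now we come to the central estimate.

\begin{prop}\label{prop:2.2}
The map $k \mapsto w_R \lambda (k) w_R$ is a bounded linear map from the $C^*$-algebra $\mc B$ to $\mc S_R$.
\end{prop}
\begin{proof}
Write $T = w_R \lambda (k) w_R$. Here $k(y,y')$ does not depend on $\sigma$. On $\Omega_{e',e}$ the map $\theta$ preserves $y$ and $b$, and it acts on $\sigma$ by the bijection \eqref{eq:1.3}. Hence $\Delta T$ vanishes on these blocks. So $\Delta T = w_R c_1 \E T$ and $\| \Delta T \|_1 \leq \Tr (w_R c_1) \| k \|$.

The nonzero entries of $\partial T$ are of the form $k(y,y')$, at positions $\omega = (\sigma,y)$, $\omega' = (\sigma,y')$ that lie in different fine blocks and satisfy $b(\omega), b(\omega') \leq R$. Fix $y$ and $y'$, and put $m = m(y)$, $m' = m(y')$.

Suppose that $m$ and $m'$ agree at all vertices within distance 1 of $\sigma$. By Lemma \ref{lem:1.1}.b, $D_m^*$ and $D_{m'}^*$ then order the vertices of $\sigma$ in the same way, so $t_m^* (\sigma) = t_{m'}^* (\sigma) =: u$. Since $m$ and $m'$ agree at $u$ and at $\theta_m (u)$, the points $\omega$ and $\omega'$ lie in the same fine block.

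Thus, for a nonzero entry, $m$ and $m'$ fail to agree at some vertex within distance 1 of $\sigma$. At that vertex $b_m$ and $b_{m'}$ are at most $R+2$. By Lemma \ref{lem:1.6}, the number of such $\sigma$ is bounded by a constant $C$ that is independent of $y$ and $y'$. We conclude that
\[
\| \partial T \|_2^2 \leq C \sum\nolimits_{y' \in Y} \tau \big( k(y_0,y') k(y_0,y')^* \big) = C \, \hat\tau (k k^*) \leq C \| k \|^2 . \qedhere
\]
\end{proof}

Let $\epsilon^+$ and $\epsilon^-$ be the projections in $\mc N$ onto the simplices of even and of odd dimension. Let $\Phi \in \mc N$ be the self-adjoint partial isometry that sends $(\sigma,y)$ to $(\Phi_{m(y)} \sigma, y)$, and that vanishes if $\sigma = \{ m(y) \}$. Let $\mc A \subset \mc N$ be the $*$-algebra generated, without any completion, by $\lambda (\mc T_0)$, $\Phi$ and $\epsilon^\pm$. Every element of $\mc A$ changes $b$ by a bounded amount, so
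\[
\mc J = \{ S \in \mc A : S = w_R S w_R \text{ for some } R \}
\]
is an ideal of $\mc A$.

\begin{lem}\label{lem:2.3}
For all $S \in \mc A$ and all $R$ we have $w_R S w_R \in \mc S_R$. Moreover $\varphi (S J) = \varphi (J S)$ for $S \in \mc A$ and $J \in \mc J$.
\end{lem}
\begin{proof}
For $R'$ large enough
\[
w_R S_1 S_2 w_R = w_R (w_{R'} S_1 w_{R'}) (w_{R'} S_2 w_{R'}) w_R .
\]
So for the first claim we may assume that $S$ is one of the generators. It suffices to find a $j$ such that the rows of $\partial S$ and $\Delta S$ indexed by $\{ a > j \}$ vanish. Indeed, the compressions of $\partial S$ and $\Delta S$ by $w_R$ are then multiples of $w_R c_j$, so of trace class.

For $\epsilon^\pm$ this is clear. For $\Phi$ it follows from \eqref{eq:1.2} and Lemma \ref{lem:1.5}.c. For $S = \lambda (k)$ we use \eqref{eq:2.1}. When $a(\sigma,y)$ is large and $k(y,y') \neq 0$, Corollary \ref{cor:1.3}.b shows that $(\sigma,y)$ and $(\sigma,y')$ lie in the same fine block. By Lemma \ref{lem:1.2}.c, $k(y,y')$ takes the same value at $\sigma$ and at $\theta_{m(y)} \sigma$.

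The second claim follows from Proposition \ref{prop:2.1}.c, because in $SJ$ and $JS$ we may replace $S$ by $w_R S w_R$ for large $R$.
\end{proof}

\subsection{Perturbation determinants} \

We attach a loop in $\overline{\mc S_R}^{\,\times}$ to every approximate symmetry in $\mc T_0$. For those in $\mc B_0$ we compute its winding number.

The projections $\epsilon^\pm$ commute with $\lambda (\mc T)$, and $\Phi^2 \epsilon^- = \epsilon^-$. Therefore
\[
\lambda^+ (k) = \epsilon^+ \lambda (k) \qquad \text{and} \qquad \lambda^- (k) = \Phi \, \epsilon^- \lambda (k) \, \Phi
\]
are $*$-homomorphisms $\mc T \to \epsilon^+ \mc N \epsilon^+$. Put $\delta = \lambda^+ - \lambda^-$.

\begin{lem}\label{lem:2.4}
\enuma{
\item $\delta (\mc T_0) \subset \mc J$.
\item For $k \in \mc B_0$ we have $\varphi (\delta (k)) = (1 - q^2) \hat\tau (k)$.
}
\end{lem}
\begin{proof}
(a) Let $\sigma, \sigma'$ have even dimension and write $m = m(y)$, $m' = m(y')$. The entry of $\lambda^- (k)$ at $((\sigma,y),(\sigma',y'))$ is $k(y,y')(\Phi_m \sigma)$ if $\Phi_m \sigma = \Phi_{m'} \sigma'$, and it is zero otherwise. When $b(\sigma,y)$ is large, \eqref{eq:2.1} and Corollary \ref{cor:1.3}.a show that this equals $\delta_{\sigma,\sigma'} k(y,y')(\sigma)$. Hence $\delta (k) = w_R \delta (k)$ for large $R$. Apply this to $k^*$ as well.\\
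(b) The diagonal entries of $\delta (k)$ vanish, except at the points $(\{m(y)\},y)$, where they equal $k(y,y)$. Thus $\delta (k)$ has the same diagonal as a trace class operator of trace $\hat\tau (k)$. Now use \eqref{eq:2.3}.
\end{proof}

We call a self-adjoint $h \in \mc T_0$ an \emph{approximate symmetry} if its spectrum lies within $1/4$ of $\{1,-1\}$. Write $h^\pm = \lambda^\pm (h)$, and choose $w = w_R$ with $\delta (h) = w \delta (h) w$. For $z \notin \mr{sp}(h) \cup \{0\}$ we consider
\begin{align*}
U(z) & = (z - h^-)(z - h^+)^{-1} = 1 + \delta (h) (z - h^+)^{-1} , \\
U(z)^{-1} & = (z - h^+)(z - h^-)^{-1} = 1 - \delta (h) (z - h^-)^{-1} .
\end{align*}
Both lie in $1 + w \mc N$, and on that set compression by $w$ is multiplicative. Hence
\begin{equation}\label{eq:2.5}
V_h (z) := w \, U(z) \, w = w + \delta (h) \cdot w \lambda \big( (z - h)^{-1} \big) w
\end{equation}
is invertible in $w \mc N w$. By Lemma \ref{lem:2.3} and the density of $\mc T_0$ it lies in $\overline{\mc S_R}$. Let $\wn (V_h)$ be the winding number of its restriction to the circle $|z - 1| = 1/2$, oriented counterclockwise.

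\begin{prop}\label{prop:2.5}
Let $h \in \mc B_0$ be an approximate symmetry, and let $p \in \mc B$ be the spectral projection for the positive part of its spectrum. Then
\[
\wn (V_h) = (q^2 - 1) \, \hat\tau (p) .
\]
\end{prop}
\begin{proof}
By \eqref{eq:2.5} and Proposition \ref{prop:2.2}, $V_h$ is a holomorphic function with values in the Banach algebra $\mc S_R$. It is defined on the connected open set $\C \setminus (\mr{sp}(h) \cup \{0\})$, and it is also holomorphic at $\infty$. By Proposition \ref{prop:2.1}.b the same goes for $V_h^{-1}$. So
\[
\psi (z) = \varphi \big( V_h (z)^{-1} V_h' (z) \big)
\]
is holomorphic there, and it is determined by its expansion in powers of $z^{-1}$.

We have $V_h^{-1} V_h' = w \, U^{-1} U' \, w$, where
\begin{align*}
U^{-1} U' & = (z - h^+) \big( (z - h^-)^{-1} - (z - h^+)^{-1} \big) (z - h^+)^{-1} \\
& = - (z - h^+) \Big( \sum\nolimits_{n \geq 1} z^{-n-1} \delta (h^n) \Big) (z - h^+)^{-1}
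\end{align*}
for large $|z|$. By Lemma \ref{lem:2.4}.a, all coefficients of this power series in $z^{-1}$ belong to $\mc J$. Since $U^{-1} U' = w \, U^{-1} U'$, they have the same diagonal entries as the coefficients of $V_h^{-1} V_h'$, and hence the same value under $\varphi$.

We apply $\varphi$ coefficient by coefficient. By Lemma \ref{lem:2.3}, the conjugation by $z - h^+$ drops out. With Lemma \ref{lem:2.4}.b we obtain
\[
\psi (z) = (q^2 - 1) \sum\nolimits_{n \geq 1} z^{-n-1} \hat\tau (h^n)
= (q^2 - 1) \big( \hat\tau ((z - h)^{-1}) - z^{-1} \big) .
\]
By analytic continuation the two outer expressions are equal on all of $\C \setminus (\mr{sp}(h) \cup \{0\})$. Integrate them over the circle $|z - 1| = 1/2$.
\end{proof}

\begin{thm}\label{thm:2.6}
If $x \in K_0 (A \rtimes_r G)$ maps to zero in $K_0 \big( (C(\overline\Sigma) \otimes A) \rtimes_r G \big)$, then $\hat\tau (x) = 0$.
\end{thm}
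\begin{proof}
Shrinking $K$ and replacing $A$ by a matrix algebra over it only rescales $\hat\tau$. So we may assume that $x = [p_0] - [p_1]$, where $p_0, p_1 \in \mc B$ are connected by a path of projections $p_t$ in $\mc T$.

Approximate $2 p_t - 1$, uniformly within $1/4$, by a piecewise linear path of self-adjoint elements $h_t \in \mc T_0$ with $h_0, h_1 \in \mc B_0$. These are approximate symmetries, and the positive spectral projections of $h_0$ and $h_1$ are equivalent in $\mc B$ to $p_0$ and $p_1$. The $h_t$ span a finite dimensional space, so one $R$ works for all of them. Then $t \mapsto V_{h_t}$ is a homotopy of loops in $\overline{\mc S_R}^{\,\times}$, and $\wn (V_{h_0}) = \wn (V_{h_1})$. As $q > 1$, Proposition \ref{prop:2.5} gives $\hat\tau (p_0) = \hat\tau (p_1)$.
\end{proof}

\section{Topological K-theory}

In this section we combine Theorem \ref{thm:2.6} with what is known about the Baum--Connes conjecture in rank one.

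We use the framework of Meyer and Nest \cite{MeNe}. All coefficient algebras are separable and all tensor products are minimal. For a second countable totally disconnected group $H$, there is a distinguished triangle $\mathsf P_H \to \C \to \mathsf N_H$ in $KK^H$ with the following properties.
\begin{itemize}
\item $\mathsf P_H$ lies in the localizing subcategory generated by the algebras induced from compact open subgroups.
\item $\mathsf N_H$ restricts to $\mathsf N_{H'}$ on any closed subgroup $H'$.
\item If $H$ has the Haagerup property, for instance if $H$ is amenable, then $\mathsf N_H \cong 0$ \cite{HiKa}.
\item The algebras for which $H$ satisfies the Baum--Connes conjecture form a localizing subcategory of $KK^H$.
\end{itemize}
For $H = PGL_3(F)$ the triangle splits, by \cite{KaSk}. So $\C \cong \mathsf P \oplus \mathsf N$ in $KK^H$, and $\gamma \in KK^H (\C,\C)$ is the projector onto $\mathsf P$. Via a homomorphism $G \to H$ and descent, $\gamma$ acts on $K_*(A \rtimes_r G)$.

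\begin{lem}\label{lem:3.1}
Let $G \to PGL_3(F)$ be a continuous homomorphism from an exact second countable locally compact group, and let $A$ be a $G$-$C^*$-algebra. Then
\[
K_* \big( (\mathsf N \otimes C(\overline\Sigma) \otimes A) \rtimes_r G \big) = 0 .
\]
\end{lem}
\begin{proof}
Let $P \subset H = PGL_3(F)$ be a maximal parabolic subgroup. It surjects onto $PGL_2(F)$, which has the Haagerup property, and the preimages of compact open subgroups are amenable. Pulling back the isomorphism $\mathsf P_{PGL_2(F)} \cong \C$, we see that $\C$ lies in the localizing subcategory of $KK^P$ generated by the algebras induced from amenable open subgroups. The tensor product of $\mathsf N$ with any such algebra is zero, so $\mathsf N \cong 0$ in $KK^P$.

By Lemma \ref{lem:1.4}, $C(\overline\Sigma)$ has a filtration by three invariant ideals. Each subquotient $E$ is a direct sum of algebras induced from compact open subgroups, or is induced from a maximal parabolic subgroup. Hence $\mathsf N \otimes E \cong 0$ in $KK^H$, and $K_* ((\mathsf N \otimes E \otimes A) \rtimes_r G) = 0$. Since $C(\overline\Sigma)$ is nuclear and $G$ is exact, the lemma follows from the six-term exact sequences.
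\end{proof}

\begin{thm}\label{thm:3.2}
Let $G$ be a second countable, exact, unimodular, totally disconnected group with a continuous homomorphism to $PGL_3(F)$. Let $A$ be a unital $G$-$C^*$-algebra with a $G$-invariant tracial state $\tau$. Then
\[
\hat\tau (\gamma x) = \hat\tau (x) \qquad \text{for all } x \in K_0 (A \rtimes_r G) .
\]
\end{thm}
\begin{proof}
The class $(1 - \gamma) x$ comes from $K_0 ((\mathsf N \otimes A) \rtimes_r G)$. Hence its image in $K_0 ((C(\overline\Sigma) \otimes A) \rtimes_r G)$ comes from the group in Lemma \ref{lem:3.1}, and is zero. Apply Theorem \ref{thm:2.6}.
\end{proof}

\begin{thm}\label{thm:3.3}
Let $G$ be a second countable, exact, unimodular, totally disconnected group. Let $F_1, \ldots, F_n$ be non-archimedean local fields and let
\[
G \to H = PGL_3(F_1) \times \cdots \times PGL_3(F_n)
\]
be a continuous homomorphism. Suppose that the preimage of every compact open subgroup of $H$ satisfies the Baum--Connes conjecture with coefficients.

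Let $A$ be a unital $G$-$C^*$-algebra. For every $x \in K_0 (A \rtimes_r G)$ there is an $x'$ in the image of $\mu_A$, such that $\hat\tau (x) = \hat\tau (x')$ for all $G$-invariant tracial states $\tau$ of $A$.
\end{thm}
\begin{proof}
Let $\gamma_i$ and $\mathsf P_i$ belong to $PGL_3(F_i)$, and put $x' = \gamma_1 \cdots \gamma_n x$. Applying Theorem \ref{thm:3.2} $n$ times, we get $\hat\tau (x') = \hat\tau (x)$.

The class $x'$ comes from $K_0 (A' \rtimes_r G)$, where $A' = \mathsf P_1 \otimes \cdots \otimes \mathsf P_n \otimes A$. This algebra lies in the localizing subcategory of $KK^G$ generated by the algebras induced from preimages of compact open subgroups of $H$. By assumption and \cite[Theorem 2.5]{ChEc}, $G$ satisfies the conjecture for those algebras, and hence for $A'$. By the naturality of the assembly map, $x'$ lies in the image of $\mu_A$.
\end{proof}

A closed subgroup of $GL_3(F)$ or $PGL_3(F)$ is exact, since it acts amenably on the flag variety \cite{Ana}. The preimages in it of compact open subgroups of $PGL_3(F)$ are amenable. Thus Theorem \ref{thm:A} is a special case of Theorem \ref{thm:3.3}.

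\section{Examples}

Finally we specialize to discrete groups. L\"uck \cite{Luc} proved that, for every discrete group $\Gamma$, the canonical trace maps the image of $\mu_\C$ into $\Lambda^\Gamma$.

\begin{thm}\label{thm:4.1}
Let $\Gamma$ be a countable group with an amenable normal subgroup $\Gamma_0$. Suppose that $\Gamma / \Gamma_0$ is isomorphic to one of the following:
\enuma{
\item a subgroup of $GL_3(k)$, for a global function field $k$;
\item a subgroup of the unitary group $U(W)$ of a nondegenerate three-dimensional Hermitian space $W$ over a CM field $E$;
\item a discrete subgroup of a finite product of groups $PGL_3(F_i)$, with $F_i$ a non-archimedean local field.
}
Then the conclusion of Theorem \ref{thm:3.3} holds for $\Gamma$, and
\[
\hat\tau \big( K_0 (C_r^* (\Gamma)) \big) \subset \Lambda^\Gamma .
\]
If $\Gamma$ is torsion-free, then $0$ and $1$ are the only idempotents in $C_r^*(\Gamma)$.
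\end{thm}
\begin{proof}
Every class in $K_0 (A \rtimes_r \Gamma)$ comes from a finitely generated subgroup, and both the assembly map and the dual traces are compatible with inclusions of groups. So we may assume that $\Gamma$ is finitely generated. It is exact, because linear groups are exact \cite{GHW} and exactness passes to extensions \cite{KiWa}.

We provide a homomorphism from $\Gamma / \Gamma_0$ to a group $H$ as in Theorem \ref{thm:3.3}, such that the preimages of compact open subgroups have the Haagerup property. In case (c) it is given.

In case (a), $\Gamma / \Gamma_0$ is discrete in $\prod_{v \in S} GL_3(k_v)$ for some finite set of places $S$. We take $H = \prod_{v \in S} PGL_3(k_v)$, and then the preimages are amenable.

In case (b), let $k$ be the maximal totally real subfield of $E$. Again $\Gamma / \Gamma_0$ is discrete in a finite product $\prod_{v \in S} U(W)(k_v)$. If $v$ splits in $E$, then $U(W)(k_v) \cong GL_3(k_v)$, and we let $H$ be the product of the $PGL_3(k_v)$ over these $v \in S$. Each of the remaining factors is $U(3)$, $U(2,1)$ or a group acting properly on a tree, so it has the Haagerup property \cite{CCJJV}. The preimage of a compact open subgroup of $H$ is discrete in the product of these factors with an amenable group, so it has the Haagerup property too.

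In all cases the preimages in $\Gamma$ are extensions of groups with the Haagerup property by $\Gamma_0$. They satisfy the Baum--Connes conjecture with coefficients by \cite{HiKa} and \cite{ChEc}. Hence Theorem \ref{thm:3.3} applies, and L\"uck's theorem yields the trace conjecture. If $\Gamma$ is torsion-free, then $\Lambda^\Gamma = \Z$. As $\hat\tau$ is faithful on $C_r^*(\Gamma)$, that rules out nontrivial projections, and hence nontrivial idempotents.
\end{proof}

\begin{ex}
Let $q$ be a power of the prime $p$, and let $\Gamma$ be the kernel of $SL_3(\F_q[t]) \to SL_3(\F_q)$. It is a non-uniform lattice in $SL_3(\F_q((t^{-1})))$, and it has property (T). Its finite subgroups are $p$-groups, of unbounded order. Therefore
\[
\hat\tau \big( K_0 (C_r^*(\Gamma)) \big) = \Z [1/p] .
\]
\end{ex}

\begin{ex}
Consider the Hermitian form $x_1 \bar x_3 + x_2 \bar x_2 + x_3 \bar x_1$ over $\Q (i)$. Let $\Gamma$ be the congruence subgroup of level 3 in its special unitary group over $\Z [i,1/5]$. This is a torsion-free, non-uniform, irreducible lattice in $SU(2,1) \times SL_3(\Q_5)$. By Theorem \ref{thm:4.1}, $C_r^*(\Gamma)$ has no nontrivial idempotents. In particular every self-adjoint element of $\C [\Gamma]$ has connected spectrum on $\ell^2 (\Gamma)$.
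\end{ex}

\begin{ex}
Let $\Gamma_1 \subset PGL_3(F)$ be a torsion-free cocompact lattice. Theorem \ref{thm:4.1} applies to the wreath products $\Z \wr \Gamma_1$ and $(\Z / 2\Z) \wr \Gamma_1$. The first one thus satisfies the Kadison--Kaplansky conjecture.

The reduced $C^*$-algebra of the second is $C(\{1,-1\}^{\Gamma_1}) \rtimes_r \Gamma_1$, and its finite subgroups are 2-groups. This algebra contains the Anderson Hamiltonians on a Cayley graph of $\Gamma_1$ whose potential takes two values, independently at each vertex and with equal probability. We obtain a gap labelling theorem: in every spectral gap, the integrated density of states of such an operator belongs to $\Z [1/2]$.
\end{ex}

\begin{thebibliography}{CCJJV}

\bibitem[Ana]{Ana} C. Anantharaman-Delaroche, \emph{Amenability and exactness for dynamical systems and their $C^*$-algebras}, Trans. Amer. Math. Soc. 354 (2002).

\bibitem[BCH]{BCH} P. Baum, A. Connes, N. Higson, \emph{Classifying space for proper actions and K-theory of group $C^*$-algebras}, Contemp. Math. 167 (1994).

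\bibitem[BlCu]{BlCu} B. Blackadar, J. Cuntz, \emph{Differential Banach algebra norms and smooth subalgebras of $C^*$-algebras}, J. Operator Theory 26 (1991).

\bibitem[BoNg]{BoNg} A. Boyer, T. Nguyen, \emph{Property RD for $\tilde A_2$ groups and boundary representations}, arXiv:2610.26506.

\bibitem[CCJJV]{CCJJV} P.-A. Cherix, M. Cowling, P. Jolissaint, P. Julg, A. Valette, \emph{Groups with the Haagerup property}, Progress in Math. 197, Birkh\"auser, 2001.

\bibitem[CEN]{CEN} J. Chabert, S. Echterhoff, R. Nest, \emph{The Connes--Kasparov conjecture for almost connected groups and for linear $p$-adic groups}, Publ. Math. IH\'ES 97 (2003).

\bibitem[ChEc]{ChEc} J. Chabert, S. Echterhoff, \emph{Permanence properties of the Baum--Connes conjecture}, Doc. Math. 6 (2001).

\bibitem[ClCr]{ClCr} P. Clare, T. Crisp, \emph{Reduced $C^*$-algebras and K-theory for reductive $p$-adic groups}, arXiv:2603.29965.

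\bibitem[Con]{Con} A. Connes, \emph{Non-commutative differential geometry}, Publ. Math. IH\'ES 62 (1985).

\bibitem[Cun]{Cun} J. Cuntz, \emph{Generalized homomorphisms between $C^*$-algebras and KK-theory}, in: Lecture Notes in Math. 1031, Springer, 1983.

\bibitem[ELN]{ELN} S. Echterhoff, K. Li, R. Nest, \emph{The orbit method for the Baum--Connes conjecture for algebraic groups over local function fields}, arXiv:1704.08548.

\bibitem[GHW]{GHW} E. Guentner, N. Higson, S. Weinberger, \emph{The Novikov conjecture for linear groups}, Publ. Math. IH\'ES 101 (2005).

\bibitem[HaSk]{HaSk} P. de la Harpe, G. Skandalis, \emph{D\'eterminant associ\'e \`a une trace sur une alg\`ebre de Banach}, Ann. Inst. Fourier 34 (1984).

\bibitem[HiKa]{HiKa} N. Higson, G. Kasparov, \emph{E-theory and KK-theory for groups which act properly and isometrically on Hilbert space}, Invent. Math. 144 (2001).

\bibitem[JuVa]{JuVa} P. Julg, A. Valette, \emph{K-theoretic amenability for $SL_2(\Q_p)$, and the action on the associated tree}, J. Funct. Anal. 58 (1984).

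\bibitem[KaSk]{KaSk} G. Kasparov, G. Skandalis, \emph{Groups acting on buildings, operator K-theory, and Novikov's conjecture}, K-Theory 4 (1991).

\bibitem[KiWa]{KiWa} E. Kirchberg, S. Wassermann, \emph{Permanence properties of $C^*$-exact groups}, Doc. Math. 4 (1999).

\bibitem[Laf1]{Laf1} V. Lafforgue, \emph{K-th\'eorie bivariante pour les alg\`ebres de Banach et conjecture de Baum--Connes}, Invent. Math. 149 (2002).

\bibitem[Laf2]{Laf2} V. Lafforgue, \emph{Un renforcement de la propri\'et\'e (T)}, Duke Math. J. 143 (2008).

\bibitem[Laf3]{Laf3} V. Lafforgue, \emph{Propri\'et\'e (T) renforc\'ee et conjecture de Baum--Connes}, in: Quanta of maths, Clay Math. Proc. 11, 2010.

\bibitem[L\"uc]{Luc} W. L\"uck, \emph{The relation between the Baum--Connes conjecture and the trace conjecture}, Invent. Math. 149 (2002).

\bibitem[MeNe]{MeNe} R. Meyer, R. Nest, \emph{The Baum--Connes conjecture via localisation of categories}, Topology 45 (2006).

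\bibitem[OAI]{OAI} OpenAI, \emph{An irrational-trace counterexample to reduced Baum--Connes}, preprint, September 2026, github.com/openai/math.

\bibitem[Pus]{Pus} M. Puschnigg, \emph{Finitely summable Fredholm modules over higher rank groups and lattices}, J. K-Theory 8 (2011).

\bibitem[RRS]{RRS} J. Ramagge, G. Robertson, T. Steger, \emph{A Haagerup inequality for $\tilde A_1 \times \tilde A_1$ and $\tilde A_2$ buildings}, Geom. Funct. Anal. 8 (1998).

\bibitem[Sol1]{Sol1} M. Solleveld, \emph{Topological K-theory of affine Hecke algebras}, Ann. K-Theory 3 (2018).

\bibitem[Sol2]{Sol2} M. Solleveld, \emph{On the Baum--Connes conjecture with coefficients for linear algebraic groups}, arXiv:1901.08807.

\bibitem[Sol3]{Sol3} M. Solleveld, \emph{Group algebras of reductive $p$-adic groups, their representations and their noncommutative geometry}, arXiv:2510.17260.

\bibitem[Wer]{Wer} A. Werner, \emph{Compactification of the Bruhat--Tits building of PGL by lattices of smaller rank}, Doc. Math. 6 (2001).

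\bibitem[Yun]{Yun} R. Yuncken, \emph{The Bernstein--Gelfand--Gelfand complex and Kasparov theory for $SL(3,\C)$}, Adv. Math. 226 (2011).

\end{thebibliography}

\end{document}
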